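# Smoothed Requests for Generalized Assignment: A Deterministic 0.637-Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Generalized Assignment Problem (GAP), items with bin-dependent sizes and values are packed into bins to maximize total value. Independent rounding of the configuration LP achieves the ratio $1-1/e\approx0.63212$. Feige and Vondrák improved this in 2006 by an extremely small constant, usually quoted as $10^{-180}$. To our knowledge, no better ratio has been proved since.

We give a deterministic polynomial-time $0.637$-approximation. For a single bin, we prove a smoothing theorem: any distribution over feasible sets can be replaced by a distribution over fractional requests that keeps $10/13$ of every marginal and never asks for more than ten times that marginal. For multiple bins, we show that the variance of these requests is paid for by the surplus that independent rounding earns over its Poisson worst case. We also show that the rounding loss tends to zero when all marginals are small.

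## 1 Introduction

Many allocation systems assign indivisible tasks to resources of limited capacity, such as jobs to machines or deliveries to vehicles. Both the capacity a task consumes and the value it creates can depend on the resource. GAP is the standard model of this problem.

The usual algorithm solves the *configuration LP*, which gives each bin a distribution over the sets that fit in it. Each bin independently requests one set, and each item goes to the requester that values it most. If many bins each request an item with small probability, the number of requests is nearly Poisson with mean one. The item is then wasted with probability $1/e$, which gives the ratio $1-1/e$ (Fleischer et al., 2011). Feige and Vondrák (2006) proved that this ratio is not optimal, but their gain has no numerical significance. This leaves the following question:

> *Can the configuration LP for GAP be rounded with a guarantee that exceeds $1-1/e$ by a non-negligible constant?*

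Our approach is related to an idea in the analysis of ride-hailing notifications by Ekbatani et al. (2026). A request with marginal $x$ does better than its Poisson counterpart by a term of order $x^2$. They spend this surplus on attenuation, which protects the small requests. We spend it on a second rounding, which does well on small requests and whose error is also of order $x^2$.

### 1.1 Our Contributions

**An improved ratio.** Our main result answers the question affirmatively.

**Theorem 1.1 (Approximation for GAP).** *GAP has a deterministic polynomial-time $0.637$-approximation algorithm. Moreover, the optimum is always at least $0.637$ times the value of the configuration LP.*

**Single bin: smoothing (Section 3).** A sampled set requests an item either fully or not at all. We keep only the *space* that the set occupies and offer it fractionally to other items that fit there. A bin can then request each item at no more than $K$ times its marginal, while losing only an $O(\log K/K)$ fraction of each marginal.

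**Multiple bins: paying for the variance (Section 4).** Consider an item whose marginals have sum $M$ and sum of squares $D$. Independent rounding allocates at least $(1-1/e)M+D/(2e)$ of it. Smoothed rounding allocates at least $0.732M-3.551D$. A convex combination cancels $D$ and leaves $0.637M$.

**Small marginals (Section 5).** If all marginals are at most $\delta$, smoothed rounding loses only an $O((\delta\ln(1/\delta))^{1/3})$ fraction of the value.

We do not determine the optimal approximation ratio or the exact integrality gap.

### 1.2 Further Related Work

**Generalized assignment.** The rounding of Shmoys and Tardos (1993) gives ratio $1/2$, as observed by Chekuri and Khanna (2005). Other algorithms approaching $1-1/e$ are due to Calinescu et al. (2011) and Ganz Rozenman et al. (2026). Closest to us is Feige and Vondrák (2006), who also give an instance with integrality gap $4/5$. Chakrabarty and Goel (2010) show that any constant ratio above $10/11$ is NP-hard to achieve.

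**Submodular welfare.** With demand queries, Feige and Vondrák (2010) beat $1-1/e$ for submodular valuations, and a recent preprint (arXiv:2612.30915) reaches $0.64443$. These results do not cover GAP, because the value of the best packable subset is not a submodular function.

**Techniques we borrow.** Our slots, and Lemma 2.4, come from Shmoys and Tardos (1993). Our sliding windows are a continuous form of the linear grouping of Fernandez de la Vega and Lueker (1981). The quadratic bound in Lemma 4.3 goes back to Scarf (1958). The slack of large marginals was also used earlier in contention resolution (Feige and Vondrák, 2010; Brubach et al., 2021). The new ingredients are the smoothing theorem and the cancellation of its variance against this slack.

### 1.3 Organization

Section 2 sets up the LP and defines plans. Section 3 treats one bin, Section 4 proves Theorem 1.1, and Section 5 treats small marginals. Section 6 lists open problems. Two elementary proofs are in the appendix.

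## 2 Preliminaries

**Bins and items.** Every bin has capacity one. In bin $i$, item $j$ has size $s_{ij}\ge0$ and value $v_{ij}\ge0$. A *configuration* of bin $i$ is a set of items, possibly empty, whose sizes in that bin sum to at most one. An *assignment* gives pairwise disjoint configurations to the bins. We write $\mathrm{OPT}$ for the maximum value of an assignment. Inequalities between vectors are coordinatewise.

### 2.1 The Configuration LP

The LP has a variable $\lambda_{i,S}\ge0$ for each bin $i$ and each of its configurations $S$:

$$
\max\ \operatorname{val}(x):=\sum_{i,j}v_{ij}x_{ij}
\quad\text{s.t.}\quad
x_{ij}=\sum_{S\ni j}\lambda_{i,S},\qquad
\sum_S\lambda_{i,S}=1,\qquad
\sum_i x_{ij}\le1 .
$$

We call the $x_{ij}$ *marginals*. The optimal value $\mathrm{LP}$ is at least $\mathrm{OPT}$.

**Proposition 2.1 (Solving the LP; Fleischer et al., 2011).** *For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm returns a feasible solution, listed by its nonzero entries, with $\operatorname{val}(x)\ge(1-\varepsilon)\mathrm{LP}$.*

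### 2.2 Slots and Plans

**Definition 2.2 (Plans).** Fix a bin $i$ and a nonnegative vector $y$ indexed by items. Its *mass* is $\sum_jy_j$, and its *volume* is $\sum_js_{ij}y_j$. Its *width* is $\max\{s_{ij}:y_j>0\}$, or zero if $y=0$. A *slot* is such a vector with mass at most one. A *plan* is a finite list of slots whose widths sum to at most one. The *request* of a plan is the sum of its slots.

Suppose that each bin $i$ has chosen a plan, with request $(X_{ij})_j$. For an item $j$ and a threshold $\tau\ge0$, define

$$
Z_j(\tau)=\sum_{i:\,v_{ij}>\tau}X_{ij}.
$$

**Proposition 2.3 (From plans to assignments).** *Given the plans, one can compute in polynomial time an assignment of value at least*

$$
\sum_j\int_0^\infty\min\{1,Z_j(\tau)\}\,d\tau .
$$

*Proof.* For each item $j$, visit the bins in nonincreasing order of $v_{ij}$. Grant bin $i$ the largest amount $a_{ij}\le X_{ij}$ that keeps the total granted at most one. The bins with $v_{ij}>\tau$ form a prefix of this order, so together they receive $\min\{1,Z_j(\tau)\}$. Hence $\sum_{i,j}v_{ij}a_{ij}$ equals the displayed quantity.

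Form a bipartite graph between slots and items. Join a slot $y$ of bin $i$ to item $j$, with weight $v_{ij}$, whenever $y_j>0$. Putting the amount $y_ja_{ij}/X_{ij}$ on this edge defines a fractional matching of weight $\sum_{i,j}v_{ij}a_{ij}$. The bipartite matching polytope is integral, so a maximum-weight matching has at least this weight. It gives each slot at most one item, no larger than the width of the slot. Every bin therefore receives a configuration. ∎

The next lemma turns a vector of small items into slots. Its proof is in Appendix A.1.

**Lemma 2.4 (Slots for small items; Shmoys and Tardos, 1993).** *A nonnegative vector with mass $\mu$, volume at most $b$ and width at most $\sigma$ can be efficiently split into $\lceil\mu\rceil$ slots whose widths sum to at most $b+\sigma$.*

## 3 Smoothing a Single Bin

In this section we fix a bin and drop the index $i$. We consider only configurations with $\lambda_S>0$.

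Call a pair of positive integers $(K,J)$ *admissible* if $K$ is even and the numbers $1,\frac13,\frac15,\dots,\frac1{K-1}$ can be divided into $J$ groups, each with sum at most one. Empty groups are allowed. The pair $(10,2)$ is admissible because $\frac13+\frac15+\frac17+\frac19=\frac{248}{315}$.

**Theorem 3.1 (Smoothing).** *Let $(K,J)$ be admissible, with a grouping given, and put $c=K/(K+J+1)$. Algorithm 1 returns a distribution over plans whose request $X$ satisfies*

$$
\mathbb E[X]=c\,x\qquad\text{and}\qquad 0\le X\le Kx\ \text{ always}.
$$

*Its running time is polynomial in $K$, $J$ and the input size.*

We split each configuration into a head and a tail. The space of a head item is offered to slightly smaller items of the same rank. The space of the tail is offered to all tail items in proportion to their marginals. A few additional plans serve what these two rules miss.

**Heads and tails.** Sort each configuration $S$ by nonincreasing size, breaking ties by index. Let $s_r(S)$ be the size of its $r$-th item, or zero if it has none. Since $S$ fits in the bin, $s_r(S)\le1/r$. The first $K$ items form the *head*. The others form the *tail*, whose total size we denote by $w(S)$.

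Let $x^r_j$ be the probability under $\lambda$ that $j$ is the $r$-th item. Let $x^{\mathrm T}_j$ be the probability that $j$ is in the tail. Then

$$
x=x^1+\dots+x^K+x^{\mathrm T}. \tag{1}
$$

**Windows.** Fix $r\le K$. Sort the configurations by nonincreasing $s_r(S)$. In this order, partition $[0,1)$ into consecutive intervals $I_r(S)$ of length $\lambda_S$.

For $z\in I_r(S)$, let $e_r(z)$ be the unit vector of the $r$-th item of $S$, or zero if there is none. Set $e_r(z)=0$ outside $[0,1)$, so that $\int e_r(z)\,dz=x^r$. Define

$$
y_r(t)=K\int_t^{t+1/K}e_r(z)\,dz,\qquad
y_{r,S}=\frac1{\lambda_S}\int_{I_r(S)}y_r(t)\,dt,\qquad
\tilde y_r=K\int_{-1/K}^0y_r(t)\,dt .
$$

**Tail budgets.** Define

$$
\sigma=\frac1{K+1},\qquad b(S)=\max\{w(S)-\sigma,0\},\qquad b_0=1-\sigma,\qquad
B=\sum_S\lambda_Sb(S)+\frac{b_0}K .
$$

For $b\in[0,b_0]$, let $\mathcal T(b)$ be the slots that Lemma 2.4 produces from the vector $(b/B)\,x^{\mathrm T}$. In particular, $\mathcal T(0)$ is empty.

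> **Algorithm 1: Smoothing one bin**
>
> 1. For each configuration $S$, create a plan of weight $\lambda_S$ with the slots $y_{1,S},\dots,y_{K,S}$ and $\mathcal T(b(S))$.
> 2. For each of the $J$ groups, create a plan of weight $1/K$. It has the slot $\tilde y_{2\ell-1}+\tilde y_{2\ell}$ for each number $\frac1{2\ell-1}$ in the group.
> 3. Create one plan of weight $1/K$ with the slots $\mathcal T(b_0)$.
> 4. Give each plan probability $c$ times its weight.

The analysis uses one lemma for the heads and one for the tails.

**Lemma 3.2 (Sliding windows).** *For every $r\le K$ and every $S$:*

1. *$y_{r,S}$ has mass at most $1$ and width at most $s_r(S)$;*
2. *$\tilde y_r$ has mass at most $1/2$ and width at most $1/r$;*
3. *$y_{r,S}\le Kx^r$ and $\tilde y_r\le Kx^r$;*
4. *$\sum_S\lambda_Sy_{r,S}+\frac1K\tilde y_r=x^r$.*

*Proof.* Each $y_r(t)$ is an average of vectors of mass at most one, and so is $y_{r,S}$. If $t\in I_r(S)$ and $z\ge t$, the sorted order shows that $e_r(z)$ has width at most $s_r(S)$. This proves part 1.

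For $t\in[-1/K,0]$, the window $[t,t+1/K]$ meets $[0,1)$ in length $t+1/K$. So $y_r(t)$ has mass at most $Kt+1$, whose average over $[-1/K,0]$ is $1/2$. Every $r$-th item has size at most $1/r$. This proves part 2.

For every $t$ we have $y_r(t)\le K\int e_r(z)\,dz=Kx^r$. Both $y_{r,S}$ and $\tilde y_r$ are averages of these vectors, which proves part 3.

The left side of part 4 is $\int_{-1/K}^1y_r(t)\,dt$. A point $z\in[0,1)$ lies in the window of $t$ exactly when $t\in[z-1/K,z]$. This interval has length $1/K$ and lies in the range of integration. Exchanging the integrals gives $\int e_r(z)\,dz=x^r$. ∎

**Lemma 3.3 (Pooling the tails).** *For every $b\in[0,b_0]$, we have $b/B\le K$, and the widths in $\mathcal T(b)$ sum to at most $b+\sigma$.*

*Proof.* The first claim follows from $B\ge b_0/K$. For the second, let $\bar w=\sum_S\lambda_Sw(S)$, which is the volume of $x^{\mathrm T}$. Since $b_0/K=\sigma$, we have

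$$
B\ge(\bar w-\sigma)+\sigma=\bar w .
$$

Thus $(b/B)x^{\mathrm T}$ has volume at most $b$. Each item in its support has rank at least $K+1$ in some configuration, so its size is at most $\sigma$. Lemma 2.4 now applies. ∎

*Proof of Theorem 3.1.* The weights sum to $1+(J+1)/K=1/c$, so line 4 defines a probability distribution. Also $b(S)\le b_0$, because $w(S)\le1$.

*Step 1: every list is a plan.* In line 1, the widths in $\mathcal T(b(S))$ sum to at most $w(S)$. This follows from Lemma 3.3 if $b(S)>0$, and the list is empty otherwise. By Lemma 3.2(1), the total width is at most $\sum_{r\le K}s_r(S)+w(S)\le1$.

In line 2, Lemma 3.2(2) shows that $\tilde y_{2\ell-1}+\tilde y_{2\ell}$ has mass at most one and width at most $\frac1{2\ell-1}$. Admissibility bounds the total width by one. In line 3, the total width is at most $b_0+\sigma=1$.

*Step 2: the upper bound.* A plan contains at most one vector for each rank $r$, and that vector is at most $Kx^r$. Its tail slots sum to at most $Kx^{\mathrm T}$. By (1), $X\le Kx$.

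*Step 3: the mean.* Each $\tilde y_r$ appears in exactly one plan. By Lemma 3.2(4), the weighted sum of the rank-$r$ vectors is $x^r$. By the definition of $B$, the weighted sum of the tail vectors is $x^{\mathrm T}$. Multiplying by $c$ and using (1) gives $\mathbb E[X]=cx$.

*Running time.* There is one plan per configuration, and $J+1$ further plans. With $m$ items, each plan has at most $K+Km$ slots. All integrands are piecewise linear with polynomially many rational breakpoints. ∎

Some loss in the mean is unavoidable.

**Example 3.4 (Smoothing has a cost).** With probability $1-\varepsilon$, let the configuration be one item of size one. With probability $\varepsilon$, let it be a fixed set of $N$ items of size $1/N$. Consider any distribution over plans with $\mathbb E[X]=cx$ and $X\le Kx$.

Let $p$ be the probability that the plan requests the large item. Such a plan has only one nonzero slot, so $p\ge c(1-\varepsilon)$. Counting the requests for small items gives $c\varepsilon N\le1+(1-p)K\varepsilon N$. Letting $N\to\infty$ and then $\varepsilon\to0$ shows that no general guarantee can exceed $c=K/(K+1)$.

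## 4 Rounding for Multiple Bins

We now run two roundings and keep the better outcome.

> **Algorithm 2: The better of two roundings**
>
> 1. *Configuration rounding.* Each bin $i$ independently samples $S$ from $\lambda_i$. Its plan has one slot for each $j\in S$, namely the unit vector of $j$. Apply Proposition 2.3.
> 2. *Smoothed rounding.* Each bin independently samples a plan from Algorithm 1 with $(K,J)=(10,2)$, so that $c=10/13$. Apply Proposition 2.3.
> 3. Return the more valuable assignment.

**Theorem 4.1 (Rounding guarantee).** *For every feasible LP solution, Algorithm 2 has expected value at least $0.63706\operatorname{val}(x)$.*

### 4.1 Surplus and Variance

The first lemma measures the surplus of Bernoulli requests over the Poisson bound. Its proof is in Appendix A.2.

**Lemma 4.2 (Quadratic surplus).** *Let $x_i\ge0$, with $M=\sum_ix_i\le1$ and $D=\sum_ix_i^2$. Then*

$$
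1-\prod_i(1-x_i)\ \ge\ \Bigl(1-\frac1e\Bigr)M+\frac D{2e}.
$$

The second lemma shows that the same quantity $D$ controls the loss of smoothed requests.

**Lemma 4.3 (Quadratic loss).** *Let $x_i$, $M$ and $D$ be as above. Let $X_i$ be independent, with $\mathbb E[X_i]=cx_i$ and $0\le X_i\le Kx_i$, and put $Z=\sum_iX_i$. For $\beta\in[0,1)$, define*

$$
q(z)=z-\frac{(z-\beta M)^2}{4(1-\beta)} .
$$

*Then $q(z)\le\min\{1,z\}$ for all $z$, and*

$$
\mathbb E[q(Z)]\ \ge\ \Bigl(c-\frac{(c-\beta)^2}{4(1-\beta)}\Bigr)M-\frac{c(K-c)}{4(1-\beta)}\,D .
$$

*Proof.* Clearly $q(z)\le z$. Put $a=\beta M\le\beta$. We have

$$
(z-a)^2-4(1-a)(z-1)=(z+a-2)^2\ge0 .
$$

For $z\ge1$ this gives $(z-a)^2\ge4(1-\beta)(z-1)$, and hence $q(z)\le1$.

Next, $\mathbb E[X_i^2]\le Kx_i\,\mathbb E[X_i]=cKx_i^2$. By independence, $\operatorname{Var}(Z)\le c(K-c)D$. The claim follows from $M^2\le M$ and the identity

$$
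\mathbb E[q(Z)]=cM-\frac{\operatorname{Var}(Z)+(c-\beta)^2M^2}{4(1-\beta)} .\qquad∎
$$

*Proof of Theorem 4.1.* For an item $j$ and a threshold $\tau$, let $M_j(\tau)$ and $D_j(\tau)$ be the sums of $x_{ij}$ and of $x_{ij}^2$ over the bins with $v_{ij}>\tau$. Then $M_j(\tau)\le1$, and

$$
\sum_j\int_0^\infty M_j(\tau)\,d\tau=\operatorname{val}(x),\qquad
\sum_j\int_0^\infty D_j(\tau)\,d\tau=\sum_{i,j}v_{ij}x_{ij}^2=:Q .
$$

*Step 1: configuration rounding.* By Proposition 2.3, the first assignment has value at least

$$
\Phi_1=\sum_j\int_0^\infty\min\{1,Z_j(\tau)\}\,d\tau .
$$

For fixed $j$, the requests $X_{ij}$ are independent Bernoulli variables with means $x_{ij}$. The integrand therefore has expectation $1-\prod_{i:\,v_{ij}>\tau}(1-x_{ij})$. Lemma 4.2 gives

$$
\mathbb E[\Phi_1]\ge\Bigl(1-\frac1e\Bigr)\operatorname{val}(x)+\frac Q{2e}. \tag{2}
$$

*Step 2: smoothed rounding.* Now let $Z_j(\tau)$ refer to the smoothed requests. Let $q_{j,\tau}$ be the polynomial of Lemma 4.3 with $\beta=1/2$ and $M=M_j(\tau)$. The second assignment has value at least

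$$
\Phi_2=\sum_j\int_0^\infty q_{j,\tau}\bigl(Z_j(\tau)\bigr)\,d\tau .
$$

Theorem 3.1 supplies the hypotheses of Lemma 4.3 with $K=10$ and $c=10/13$. The two coefficients are

$$
\frac{10}{13}-\frac12\Bigl(\frac7{26}\Bigr)^2=\frac{991}{1352},
\qquad
\frac12\cdot\frac{10}{13}\cdot\frac{120}{13}=\frac{600}{169}.
$$

Therefore

$$
\mathbb E[\Phi_2]\ge\frac{991}{1352}\operatorname{val}(x)-\frac{600}{169}\,Q. \tag{3}
$$

*Step 3: cancellation.* Add $0.951$ times (2) to $0.049$ times (3). The coefficient of $Q$ is positive, because

$$
\frac{0.951}{2e}>0.1749>0.1740>0.049\cdot\frac{600}{169}.
$$

The coefficient of $\operatorname{val}(x)$ is

$$
0.951\Bigl(1-\frac1e\Bigr)+0.049\cdot\frac{991}{1352}>0.601146+0.035916>0.63706 .
$$

Since $Q\ge0$, we conclude that

$$
\max\{\mathbb E[\Phi_1],\mathbb E[\Phi_2]\}\ge0.63706\operatorname{val}(x). \tag{4}
$$

Algorithm 2 returns value at least $\max\{\Phi_1,\Phi_2\}$, which proves the theorem. ∎

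### 4.2 Derandomization

As in Ekbatani et al. (2026), we remove the randomness by the method of conditional expectations.

*Proof of Theorem 1.1.* Apply Proposition 2.1 with $\varepsilon=5\cdot10^{-5}$. In rounding $k\in\{1,2\}$, process the bins one at a time. For each bin, choose the plan that maximizes the conditional expectation of $\Phi_k$. This expectation never decreases, so the final plans satisfy $\Phi_k\ge\mathbb E[\Phi_k]$.

Each bin has polynomially many plans. The integrals over $\tau$ are finite sums, since the integrands change only at the values $v_{ij}$ and vanish beyond the largest one. For $\Phi_1$, each conditional expectation is one minus a product of known probabilities. For $\Phi_2$, it depends only on the fixed requests and on the means and variances of the others. The procedure therefore takes polynomial time.

By (4) and Proposition 2.3, the better assignment has value at least

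$$
0.63706\,(1-\varepsilon)\,\mathrm{LP}\ \ge\ 0.637\,\mathrm{LP}\ \ge\ 0.637\,\mathrm{OPT}.
$$

This proves both claims. ∎

## 5 Small Marginals: Improved Guarantees

Take $n$ bins and $n$ items, with all sizes and values equal to one and all marginals equal to $1/n$. Configuration rounding obtains a fraction $1-(1-1/n)^n$ of the value, which tends to $1-1/e$. Smoothing removes this loss on every instance with small marginals.

**Theorem 5.1 (Asymptotically lossless rounding).** *Suppose a feasible LP solution has $x_{ij}\le\delta\le1/2$ for all $i,j$. In deterministic time polynomial in the input size and $1/\delta$, one can find an assignment of value at least*

$$
\Bigl(1-O\bigl((\delta\ln(1/\delta))^{1/3}\bigr)\Bigr)\operatorname{val}(x).
$$

*Proof.* For even $K$, put $J=2+\lceil\ln K\rceil$. We first check that $(K,J)$ is admissible. Place the number $1$ in its own group. The remaining numbers are each at most $1/3$ and sum to at most $\frac12\ln K$. Fill groups greedily, opening a new one only when the next number does not fit. Every closed group has sum above $2/3$, so at most $2+\frac34\ln K$ groups are used in total.

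Run smoothed rounding with this pair, and apply Lemma 4.3 with $\beta=c$. We have $D_j(\tau)\le\delta M_j(\tau)$ and $c/(1-c)=K/(J+1)$. Integrating and derandomizing as in Section 4 gives the ratio

$$
c-\frac{c(K-c)\,\delta}{4(1-c)}\ \ge\ 1-\frac{J+1}K-\frac{K^2\delta}{4(J+1)} .
$$

Let $K$ be the smallest even integer that is at least $(\ln^2(1/\delta)/\delta)^{1/3}$. Then $J=\Theta(\ln(1/\delta))$, and both error terms have the stated order. ∎

## 6 Conclusion & Open Problems

Independent rounding is weakest when marginals are small. In that case a knapsack can spread its requests over many items at little cost. When marginals are large, spreading creates variance, but independent rounding earns a surplus of the same order. Combining the two gives a deterministic $0.637$-approximation for GAP.

**Open problems.** The integrality gap of the configuration LP now lies between $0.637$ and $4/5$, and its exact value remains open. Theorem 3.1 loses a fraction $O(\log K/K)$, while Example 3.4 forces only $1/(K+1)$. A sharper smoothing theorem would improve the ratio directly. It would also be interesting to treat bins with several capacity constraints, where sizes are no longer totally ordered.

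## Appendix A: Deferred Proofs

### A.1 Proof of Lemma 2.4

Sort the support of the vector by nonincreasing size, and lay its coordinates end to end on $[0,\mu]$. Cut this interval at the integers. The pieces are $\lceil\mu\rceil$ slots, and all but possibly the last have mass one.

The first slot has width at most $\sigma$. The width of any later slot is at most the smallest size in the preceding slot. Since the preceding slot has mass one, that size is at most its volume. The widths of the later slots therefore sum to at most $b$. ∎

### A.2 Proof of Lemma 4.2

For $x\in[0,1]$, the series of the logarithm gives $1-x\le\exp(-x-x^2/2-x^3/3)$. By Cauchy–Schwarz, $D^2\le M\sum_ix_i^3\le\sum_ix_i^3$. Hence

$$
\prod_i(1-x_i)\le e^{-M}\,e^{-D/2-D^2/3}.
$$

Since $0\le D\le1$,

$$
-\ln\Bigl(1-\frac D2\Bigr)=\sum_{k\ge1}\frac{(D/2)^k}k
\le\frac D2+\frac{D^2}8\sum_{k\ge0}2^{-k}
=\frac D2+\frac{D^2}4 .
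$$

Thus $e^{-D/2-D^2/3}\le1-D/2$. Finally, $e^{-M}\ge1/e$, and convexity gives $e^{-M}\le1-(1-1/e)M$ on $[0,1]$. Therefore

$$
\prod_i(1-x_i)\ \le\ e^{-M}-\frac D{2e}\ \le\ 1-\Bigl(1-\frac1e\Bigr)M-\frac D{2e}.\qquad∎
$$
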